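# An algebraic criterion for the curse of dimensionality in tensor product problems with function values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a univariate functional violates a homogeneous polynomial identity satisfied by all point evaluations. We prove that approximating its tensor powers then requires exponentially many function values. This holds for all deterministic algorithms, all error levels, and all tensor norms of $L_q$ type with $1<q\le\infty$. The criterion is also necessary in finite-dimensional spaces and in the usual Sobolev, Korobov, Hermite and Gaussian Hilbert spaces. We deduce that the $L_p$-discrepancy with arbitrary real weights suffers from the curse of dimensionality for every $1\le p<\infty$. We also classify, under explicit hypotheses, the algebraic tractability of weighted linear tensor product problems when only function values are available.

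## 1. Introduction

### 1.1 Previous results

The tractability of weighted linear tensor product problems is well understood when arbitrary linear functionals may be evaluated. Wang and Xi [WX] recently settled the absolute error criterion for product weights, complementing [NW08]. That theory rests on counting eigenvalues.

In applications one usually has only function values. Eigenvalues then do not determine the complexity, even for a single functional such as an integral. To my knowledge, the best results for this case are the following.

- **Hilbert spaces.** Novak and Woźniakowski [NW01, NW10] proved the curse for kernels with a suitable decomposable part, and obtained conditions on weights. Vybíral [V] and Hinrichs, Krieg, Novak and Vybíral [HKNV] treated certain analytic kernels through a Schur product inequality. Novak [N] asked whether similar bounds exist in Banach spaces.
- **Banach spaces.** Novak and Pillichshammer [NP24] proved the curse when the worst-case function has a suitable decomposition, and more generally for nonnegative quadrature weights. Sengelen Sevim proved it for functions with all derivatives bounded by one, using rank-one matrices; see [NS].
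- **Discrepancy.** With arbitrary real weights, the curse for the star $L_p$-discrepancy was known for $p=2$ [NW01] and $p=2\ell/(2\ell-1)$ [NP23]. With nonnegative weights it is known for $1<p<\infty$ (see the survey [NP26]) and for $p=1$ [DS].
- **Operators.** Novak and Woźniakowski [NW16, NW18] proved quasi-polynomial tractability with function values under three conditions. The third is that the top eigenfunction represents a multiple of a point evaluation. It was known to be necessary only for some spaces.

We prove one criterion that applies in all these settings. All spaces are real.

### 1.2 The main theorem

Let $\nu$ be a $\sigma$-finite measure, let $1<q\le\infty$, and let $F$ be a linear subspace of $L_q(\nu)$. Give the algebraic tensor power $F^{\otimes d}$ the norm of $L_q(\nu^d)$. For example, mixed Sobolev norms arise by identifying a function $f$ with $(f,f',\dots,f^{(r)})$.

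Let $L\neq0$ be a bounded functional on $F$ that attains its norm. Attainment is automatic if $F$ is closed and $q<\infty$. Let $\Sigma$ be any nonempty set of linear functionals on $F$; in applications these are the point evaluations. An *$n$-term rule* is a functional
$$Q=\sum_{i=1}^n w_i\,\ell_{i1}\otimes\dots\otimes\ell_{id},\qquad w_i\in\mathbb R,\quad \ell_{ij}\in\Sigma .$$
Its worst-case error is $\|L^{\otimes d}-Q\|$, and the initial error is $\|L\|^d$. By the Smolyak–Bakhvalov theorem, adaptive and nonlinear deterministic algorithms are no better than such rules [NW08, Ch. 4].

**Definition.** $L$ is *separated* from $\Sigma$ if there are $f_1,\dots,f_m\in F$ and a homogeneous polynomial $P$ such that
$$P(\ell f_1,\dots,\ell f_m)=0\quad\text{for all }\ell\in\Sigma,\qquad P(Lf_1,\dots,Lf_m)\ne0 .$$

This is a univariate condition, and it does not involve the norm.

**Theorem 1.**

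(a) *If $L$ is separated from $\Sigma$, there is $c>0$ such that, for all $d$, $n$ and all $n$-term rules $Q$,*
$$\|L^{\otimes d}-Q\|\ \ge\ \bigl(1-5ne^{-cd}\bigr)\,\|L\|^d .$$

(b) *If $L$ is not separated and $\dim F=N<\infty$, then $L^{\otimes d}$ equals a rule with at most $\binom{d+N-1}{N-1}$ terms.*

In finite dimension, therefore, the problem is either solvable exactly at polynomial cost or exponentially hard at every normalized error level below one.

Separation is easy to check. Integration against a probability measure is separated from the point evaluations if $F$ contains either of the following:

- two functions with disjoint supports and nonzero integrals (take $P=y_1y_2$);
- the functions $1,f,f^2$, where $f$ has positive variance (take $P=y_1y_3-y_2^2$).

With $q=\infty$, the second case includes Sengelen Sevim's curse, with a worse base.

The restriction $q>1$ is necessary. Take $F=\ell_1^2$, $L=(1,0)$ and $\Sigma=\{(1,1),(1,-1)\}$. Then $L$ is separated. Yet Hoeffding's inequality and a union bound over $2^d$ coordinates give error $\varepsilon$ with $O(d/\varepsilon^2)$ random terms.

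### 1.3 Discrepancy with arbitrary weights

Let $(C_t)$ be the family of anchored intervals $[0,t)$, of all subintervals, or of all periodic intervals in $[0,1)$. Let $\nu$ be Lebesgue measure on the parameters. For a rule $Q$ with nodes $x_i$ and real weights $w_i$, put
$$D_p(Q)=\Bigl\|\prod_{j=1}^d|C_{t_j}|-\sum_{i=1}^n w_i\prod_{j=1}^d\mathbf 1_{C_{t_j}}(x_{ij})\Bigr\|_{L_p(\nu^d)} .$$
This is the star, extreme or periodic $L_p$-discrepancy.

Throughout, coordinate weights $\gamma_j\in(0,1]$ may depend on $d$. We write
$$\gamma_u=\prod_{j\in u}\gamma_j,\qquad \Gamma_d=\sum_{j=1}^d\gamma_j .$$
The weighted discrepancy is $\bigl(\sum_{u\subseteq[d]}\gamma_uD_p(Q_u)^p\bigr)^{1/p}$. Here $Q_u$ is the projection of $Q$ to the coordinates in $u$, and $D_p(Q_\emptyset)=|1-\sum_i w_i|$.

**Theorem 2.** *Let $1\le p<\infty$. For each of the three discrepancies there is $c>0$ such that, for arbitrary real quadrature weights,*
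$$D_p(Q)\ge(1-5ne^{-cd})\,D_p(0).$$
*The number $n(\varepsilon,d)$ of nodes needed to reduce the initial weighted discrepancy by the factor $\varepsilon\in(0,1)$ satisfies*
$$c_\varepsilon\, e^{c'\Gamma_d}\ \le\ n(\varepsilon,d)\ \le\ C\varepsilon^{-C}e^{C\Gamma_d}.\tag{1}$$
*The constants are positive and independent of $d$ and of the weights. Only $c_\varepsilon$ depends on $\varepsilon$.*

Any estimate of the form (1) immediately determines the algebraic tractability notions, defined as in [WX]:

| Property | Holds if and only if |
|---|---|
| strong polynomial tractability | $\sup_d\Gamma_d<\infty$ |
| polynomial or quasi-polynomial tractability | $\Gamma_d=O(\ln d)$ |
| $(s,t)$-weak tractability | $\Gamma_d=o(d^t)$ |
| uniform weak tractability | $\Gamma_d=o(d^t)$ for all $t>0$ |
| curse of dimensionality | $\limsup_d\Gamma_d/d>0$ |

Conditions of this type go back to Sloan and Woźniakowski [SW], who considered equal-weight rules in a particular Sobolev space.

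### 1.4 Weighted linear tensor product problems

We now take the model of [WX], with function values as information. Let $H$ be a separable Hilbert space of functions on $D$ with reproducing kernel $K$. Let $S:H\to G$ be a nonzero compact operator into a Hilbert space. Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of $S^*S$, and let $g$ be a unit eigenfunction for $\lambda_1$. Put
$$Lf=\langle f,g\rangle,\qquad \|f\|_\gamma^2=(Lf)^2+\gamma^{-1}\|f-(Lf)g\|^2 .$$
The problem is to approximate $S^{\otimes d}$ on $H_{\gamma_1}\otimes\dots\otimes H_{\gamma_d}$ with error $\varepsilon\lambda_1^{d/2}$, where $0<\varepsilon<1$. Write $n^{\rm std}(\varepsilon,d)$ for the complexity with function values and $n^{\rm all}(\varepsilon,d)$ for that with arbitrary continuous functionals. Our lower bounds also hold for the absolute error criterion when $\lambda_1\ge1$.

Call $H$ *regular* if it has a dense subspace $\rho\mathcal A$ of the following form. The function $\rho$ has no zeros, $\mathcal A$ is a unital algebra of functions on $D$, and every unital homomorphism $\mathcal A\to\mathbb R$ is a point evaluation.

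Such algebras include the smooth functions on a compact interval or manifold, the trigonometric polynomials on the circle, and the polynomials on $\mathbb R$. So the unanchored Sobolev spaces, Korobov spaces, Hermite spaces and Gaussian kernel spaces on these domains are regular, under any equivalent Hilbert norm.

For one upper bound we use the following hypothesis.

**(U)** There are a $\sigma$-finite measure $\mu$, for which the functions in $H$ are measurable, and a bounded measurable function $\psi$ such that, for all $f\in H$,
$$\int K(x,x)\,d\mu<\infty,\qquad \|Sf\|\le C_0\|f\|_{L_2(\mu)},\qquad Lf=\int fg\psi\,d\mu .$$

Every $L_2$-approximation problem with finite trace satisfies (U), with $\psi=1/\lambda_1$. So does every $S$ that is bounded in the $L_2$ norm of a finite measure $\mu_0$, provided $K$ is bounded and $\inf|g|>0$. In that case write $Lf=\int f\varphi\,d\mu_0$ and take $\mu=(1+|\varphi|)\mu_0$.

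**Theorem 3.** *The positive constants below are independent of $\varepsilon$, $d$ and the weights.*

(a) *If $L$ is separated from the point evaluations, then $n^{\rm std}(\varepsilon,d)\ge(1-\varepsilon^2)e^{a\Gamma_d}$.*

(b) *If (U) holds, then $n^{\rm std}(\varepsilon,d)\le C\varepsilon^{-C}e^{C\Gamma_d}$.*

(c) *Suppose that $L$ is a multiple of a point evaluation, and that the univariate complexity with function values is polynomial in $1/\varepsilon$. Then*
$$n^{\rm all}(\varepsilon,d)\le n^{\rm std}(\varepsilon,d)\le C\bigl(n^{\rm all}(\varepsilon,d)/\varepsilon\bigr)^C .$$

(d) *If $H$ is regular, then $L$ is either separated or a multiple of a point evaluation.*

For regular spaces satisfying (U), this is a complete classification. If $g$ is a multiple of some $K(\cdot,x)$, function values and arbitrary functionals give the same algebraic tractability. Otherwise (1) holds and the table applies, whatever the smoothness of the space.

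For unweighted problems, (U) is not needed.

**Corollary 4.** *Let $H$ be regular and let all $\gamma_j=1$. With function values:*

- *the curse of dimensionality is absent if and only if $\lambda_2<\lambda_1$ and $g$ is a multiple of some $K(\cdot,x)$;*
- *quasi-polynomial tractability holds if and only if, in addition, the univariate complexity is polynomial in $1/\varepsilon$.*

Thus the three sufficient conditions of [NW18] are necessary in every regular space.

We do not claim that separation is necessary for the curse in every infinite-dimensional space, and we do not optimize the exponential rates.

### 1.5 Sources of ideas

The proof turns the polynomial identity into a singular matrix pencil, in the spirit of Valiant's determinantal representations [Va]. Multiplicative rank bounds are familiar from tensor rank theory [CGJ], and rank-one structure underlies [V, HKNV, NS].

Two further steps make the method general. First, we insert the pencil only in a sparse random set of coordinates, which removes all loss in the norm. Second, a random restriction argument reaches the endpoint $q=\infty$, where uniform convexity is unavailable.

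## 2. A rank inequality

In Sections 2–4, assume that $L$ is separated. Normalize $\|L\|=1$, and fix $g\in F$ with $\|g\|=Lg=1$. Functionals act on matrices entrywise.

**Lemma 5.** *There is a square matrix $U$ with entries in $\ker L$ and trace zero such that $\ell(g)I+\ell(U)$ is singular for every $\ell\in\Sigma$.*

*Proof.* Put $u_i=f_i-(Lf_i)g\in\ker L$ and
$$\tilde P(y,z)=\frac{P(yLf_1+z_1,\dots,yLf_m+z_m)}{P(Lf_1,\dots,Lf_m)} .$$
Then $\tilde P(\ell g,\ell u_1,\dots,\ell u_m)=0$ for $\ell\in\Sigma$.

Let $k\ge1$ be the degree of $P$. Let $\omega$ range over the words of length less than $k$ in the alphabet $[m]$, and let $z^\omega$ be the corresponding monomial. We can write
$$\tilde P(y,z)=y^k+\sum_{\omega,i}c_{\omega,i}\,y^{k-1-|\omega|}z^\omega z_i .$$
Define a matrix $A(z)$, linear in $z$ and indexed by these words, by
$$(A(z)\xi)_\emptyset=\sum_{\omega,i}c_{\omega,i}z_i\xi_\omega,\qquad (A(z)\xi)_{\omega i}=-z_i\xi_\omega\quad(|\omega|<k-1).$$
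If $y\ne0$ and $\tilde P(y,z)=0$, then the nonzero vector $\xi_\omega=z^\omega y^{-|\omega|}$ lies in the kernel of $yI+A(z)$.

Take the block diagonal matrix $U=\operatorname{diag}\bigl(A(u),-\operatorname{tr}A(u),0\bigr)$. The first block gives singularity when $\ell g\ne0$, and the last block gives it when $\ell g=0$. ∎

Given $v_0,\dots,v_J$ and $\mathbf i\in\{0,\dots,J\}^d$, write
$$v_{\mathbf i}=v_{i_1}\otimes\dots\otimes v_{i_d},\qquad |\mathbf i|=\#\{j:i_j\ne0\},\qquad \gamma_{\mathbf i}=\prod_{j:\,i_j\ne0}\gamma_j .$$

**Lemma 6.** *Put $v_0=g$. There are $a\in(0,1]$ and $v_1,\dots,v_J\in\ker L$ with $\sum_{i\ge1}\|v_i\|^2\le1/4$ such that, for all $d$, all $\gamma\in[0,1]^d$ and all $n$-term rules $Q$,*
$$Q(g^{\otimes d})^2\ \le\ n\,e^{-a\sum_j\gamma_j}\sum_{\mathbf i}\gamma_{\mathbf i}\,Q(v_{\mathbf i})^2 .\tag{2}$$

*Proof.* Let the matrix $U$ of Lemma 5 have size $r$. Let $v_1,\dots,v_J$ be the $J=r^2$ entries of $U/\sqrt{Br}$, where $B\ge1$ is large enough for the norm condition. Put $a=1/(Br)$.

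For a square matrix $X$, let $\tau(X)$ and $\operatorname{rk}(X)$ be its trace and rank, each divided by its size. Let $\Pi$ be the orthogonal projection onto the range of $X$. Cauchy–Schwarz applied to $\tau(X)=\tau(\Pi X)$ gives
$$\tau(X)^2\le\operatorname{rk}(X)\,\tau(X^TX).\tag{3}$$

Choose independent random matrices $M_1,\dots,M_d$ with entries in $F$. With probability $\gamma_j/B$, let $M_j=gI+U$. Otherwise let $M_j$ be the $1\times1$ matrix $g$. Since $\operatorname{tr}U=0$, for all $\ell,\ell'\in\Sigma$ we have
$$\tau(\ell M_j)=\ell g,\qquad \mathbb E\operatorname{rk}(\ell M_j)\le1-a\gamma_j,$$
$$\mathbb E\,\tau\bigl((\ell M_j)^T(\ell'M_j)\bigr)=\ell(g)\ell'(g)+\gamma_j\sum_{i\ge1}\ell(v_i)\ell'(v_i).$$

Put $X=\sum_iw_i\bigotimes_j\ell_{ij}(M_j)$. Trace and rank are multiplicative under Kronecker products, and rank is subadditive. Hence
$$\tau(X)=Q(g^{\otimes d}),\qquad \mathbb E\operatorname{rk}X\le ne^{-a\sum_j\gamma_j},\qquad \mathbb E\,\tau(X^TX)=\sum_{\mathbf i}\gamma_{\mathbf i}Q(v_{\mathbf i})^2 .$$
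Take square roots in (3), take expectations, and apply Cauchy–Schwarz. ∎

## 3. Proof of Theorem 1(a) for $q<\infty$

**Lemma 7.** *Let $1<p<\infty$ and $1/p+1/q=1$. Let $h\in L_p(\nu)$ and $v_0,\dots,v_J\in L_q(\nu)$ satisfy*
$$\|h\|_p=\|v_0\|_q=\langle h,v_0\rangle=1,\qquad \langle h,v_i\rangle=0\ \ (i\ge1),\qquad \sum_{i\ge1}\|v_i\|_q^2\le\tfrac14 .$$
*Then every $\phi\in L_p(\nu^d)$ satisfies*
$$\sum_{\mathbf i}(p-1)^{|\mathbf i|}\langle\phi,v_{\mathbf i}\rangle^2\le\|\phi\|_p^2\qquad\text{if }p\le2,\tag{4}$$
$$\sum_{\mathbf i}|\langle\phi,v_{\mathbf i}\rangle|^p\le\|\phi\|_p^p\qquad\text{if }p\ge2.\tag{5}$$

*Proof.* First let $d=1$. Put $y=\langle\phi,v_0\rangle$, $x=(\phi+yh)/2$ and $z=(\phi-yh)/2$. Then
$$\|x\|_p\ge|y|,\qquad \sum_{i\ge1}\langle\phi,v_i\rangle^2\le\|z\|_p^2 .$$
We use the Ball–Carlen–Lieb inequality [BCL] and Clarkson's inequality:
$$\|x\|_p^2+(p-1)\|z\|_p^2\le\tfrac12\bigl(\|x+z\|_p^2+\|x-z\|_p^2\bigr)\qquad(p\le2),$$
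$$\|x\|_p^p+\|z\|_p^p\le\tfrac12\bigl(\|x+z\|_p^p+\|x-z\|_p^p\bigr)\qquad(p\ge2).$$
They give $y^2+2(p-1)\|z\|_p^2\le\|\phi\|_p^2$ and $|y|^p+2\|z\|_p^p\le\|\phi\|_p^p$, respectively. This proves both claims for $d=1$.

Inequality (5) extends to all $d$ by Fubini's theorem. For (4), use induction. For $\mathbf i\in\{0,\dots,J\}^{d-1}$, put $\phi_{\mathbf i}(t)=(p-1)^{|\mathbf i|/2}\langle\phi(\cdot,t),v_{\mathbf i}\rangle$. By the case $d=1$, the left side of (4) is at most
$$\sum_{\mathbf i}\|\phi_{\mathbf i}\|_p^2\le\Bigl\|\Bigl(\sum_{\mathbf i}\phi_{\mathbf i}^2\Bigr)^{1/2}\Bigr\|_p^2\le\|\phi\|_p^2 .$$
The first step is the reverse Minkowski inequality for the exponent $p/2\le1$. The second is the induction hypothesis. ∎

We may assume $\|L^{\otimes d}-Q\|\le1$, so that $\|Q\|\le2$. By Hahn–Banach, $L$ and $Q$ are represented by $h\in L_p(\nu)$ and $\phi\in L_p(\nu^d)$ with the same norms.

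If $p\le2$, take all $\gamma_j=p-1$ in (2). Then (4) gives $Q(g^{\otimes d})^2\le4ne^{-a(p-1)d}$.

If $p>2$, put $\sigma=p/(p-2)>1$ and choose $\gamma\in(0,1]$ with $J\gamma^{\sigma-1}\le a/2$. Hölder's inequality and (5) give
$$\sum_{\mathbf i}\gamma^{|\mathbf i|}Q(v_{\mathbf i})^2\le4(1+J\gamma^\sigma)^{d/\sigma}\le4e^{a\gamma d/2}.$$
So (2) yields $Q(g^{\otimes d})^2\le4ne^{-a\gamma d/2}$.

In both cases, testing on $g^{\otimes d}$ gives $\|L^{\otimes d}-Q\|\ge1-2\sqrt n\,e^{-cd}$ for some $c>0$. ∎

## 4. Proof of Theorem 1(a) for $q=\infty$

The gain in Section 3 vanishes as $p\downarrow1$. An $L_1$ approximation may also have tall spikes of small total mass, which spoil every $L_p$ estimate with $p>1$. We show that, after most coordinates are fixed at random, these spikes typically have exponentially small mass.

Assume $n\ge1$ and $\|L^{\otimes d}-Q\|\le1$; otherwise there is nothing to prove.

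**Step 1: reduction to a finite probability space.** Give $\Omega=[J]\times\{\pm1\}$ the uniform probability measure, and put $N=2J$. Define $\phi_{(i,\sigma)}=g+\sigma v_i$. Then $L\phi_\omega=1$ for every $\omega\in\Omega$. Also $\mathbb E_\omega|\phi_\omega|\le1$ almost everywhere, because
$$\tfrac12\bigl(|g+v_i|+|g-v_i|\bigr)=\max(|g|,|v_i|)\le1 .$$

For $t\in\Omega^d$, put $\phi_t=\bigotimes_j\phi_{t_j}$ and $R(t)=Q(\phi_t)$. We call $R$ the *transform* of $Q$. For any signs $\epsilon_t$, the function $\mathbb E_t\epsilon_t\phi_t$ lies in the unit ball of $F^{\otimes d}$. Choosing $\epsilon_t$ to be the sign of $1-R(t)$ gives
$$\|1-R\|_1\le\|L^{\otimes d}-Q\|,\qquad\text{and hence}\qquad \|R\|_1\le2.\tag{6}$$

Set
$$\alpha=\frac a{16J^4},\qquad s=\frac\alpha{4\ln N}<\frac18,\qquad m=\Bigl\lfloor\frac{\alpha d}{2N}\Bigr\rfloor .$$
It suffices to prove
$$\|1-R\|_1\ge1-4ne^{-\alpha sm}.\tag{7}$$
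Indeed $4e^{\alpha s}<5$, so the theorem then follows with $c=\alpha^2s/(2N)$. Since (7) is trivial for $m=0$, assume $m\ge1$.

**Step 2: an $L_{1+s}$ inequality.** Let $\psi$ be the transform of an $n$-term rule $Q'$ in $m$ variables. On $\Omega$, define $\tilde v_0=1$ and, for $i\ge1$,
$$\tilde v_i(i',\sigma)=\frac{\sigma\,\mathbf 1_{i=i'}}{2J}.$$
Then $Q'(v_{\mathbf i})=(2J^2)^{|\mathbf i|}\langle\psi,\tilde v_{\mathbf i}\rangle$. The functions $\tilde v_i$ satisfy the hypotheses of Lemma 7 with $h=1$ and $p=1+s$. Apply (2) with all $\gamma_j=s/(4J^4)$, and then (4). Writing $\bar\psi$ for the mean of $\psi$, we obtain
$$|\bar\psi|\le\sqrt n\,e^{-2\alpha sm}\,\|\psi\|_{1+s}.\tag{8}$$

**Step 3: one exceptional set for each block.** Let $b\subseteq[d]$ have $m$ elements. Let $V_b$ be the span of the transforms of the $n$ functionals $\bigotimes_{j\in b}\ell_{ij}$. It is a space of functions on $\Omega^b$, of dimension at most $n$. Every element of $V_b$ satisfies (8). Every slice of $R$ obtained by fixing the coordinates outside $b$ belongs to $V_b$.

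Choose an Auerbach basis $(\psi_k)$ of $V_b$ in the $L_1$ norm. This means that the basis vectors and their coordinate functionals have norm one. With $W_b=\sum_k|\psi_k|$, we have
$$\|W_b\|_1\le n,\qquad |\psi|\le\|\psi\|_1W_b\quad\text{for all }\psi\in V_b .$$
By Markov's inequality, the set $B_b=\{W_b>ne^{\alpha m}\}$ has probability at most $e^{-\alpha m}$.

Let $\psi\in V_b$ and put $\beta=\|\psi\mathbf 1_{B_b}\|_1$. Outside $B_b$ we have $|\psi|\le ne^{\alpha m}\|\psi\|_1$. On $B_b$ we have $|\psi|\le N^m\beta$. Apply $\|f\|_{1+s}\le\|f\|_1^{1/(1+s)}\|f\|_\infty^{s/(1+s)}$ to both parts:
$$\|\psi\|_{1+s}\le n^se^{\alpha sm}\|\psi\|_1+N^{sm}\beta .$$
Since $N^{sm}=e^{\alpha m/4}$, inequality (8) gives
$$|\bar\psi|\le ne^{-\alpha sm}\|\psi\|_1+\sqrt n\,e^{\alpha m/4}\beta .\tag{9}$$

**Step 4: a random slice has little exceptional mass.** Choose the $m$-element set $b$ and the point $t\in\Omega^d$ independently and uniformly. Let $\psi\in V_b$ be the slice of $R$ through $t$, and let $\beta=\beta(b,t)$ be as in Step 3. With $b'$ an independent copy of $b$, define
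$$\theta(t)=e^{-\alpha m}+\mathbb P_{b'}(t_{b'}\in B_{b'}),\qquad \theta^*(b,t)=\max\{\theta(t'):t'=t\text{ outside }b\}.$$
The function $\theta^*(b,t)$ does not depend on $t_b$, and it is at least $\theta(t)$. Therefore
$$\mathbb E\frac{\beta}{\theta^*}=\mathbb E_{b,t}\frac{|R(t)|\,\mathbf 1_{B_b}(t_b)}{\theta^*(b,t)}\le\mathbb E_t\,|R(t)|\,\frac{\mathbb P_b(t_b\in B_b)}{\theta(t)}\le2 .\tag{10}$$

Next fix $b$ and $b'$. Consider the event that $t_{b'}$ can be moved into $B_{b'}$ by changing only coordinates in $b\cap b'$. Its probability is at most $N^{|b\cap b'|}e^{-\alpha m}$. Moreover,
$$\mathbb E_{b'}N^{|b\cap b'|}=\sum_{u\subseteq b}(N-1)^{|u|}\,\mathbb P(u\subseteq b')\le\Bigl(1+\frac{Nm}d\Bigr)^m\le e^{\alpha m/2}.$$
Moving the maximum in $\theta^*$ inside the average over $b'$, we get $\mathbb E\theta^*\le2e^{-\alpha m/2}$. By (10) and Cauchy–Schwarz,
$$\mathbb E\sqrt\beta\le2e^{-\alpha m/4}.\tag{11}$$

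**Step 5: conclusion.** For $x,y\ge0$ we have $\min(1,x+y)\le x+\sqrt y$. Also $\mathbb E\|\psi\|_1=\|R\|_1\le2$. So (9) and (11) imply
$$\mathbb E\min(1,|\bar\psi|)\le2ne^{-\alpha sm}+2n^{1/4}e^{-\alpha m/8}\le4ne^{-\alpha sm}.$$
Finally,
$$\|1-R\|_1\ge\mathbb E|1-\bar\psi|\ge1-\mathbb E\min(1,|\bar\psi|).$$
This proves (7). ∎

## 5. Proofs of Theorem 1(b) and Theorem 2

*Proof of Theorem 1(b).* Suppose that $L^{\otimes d}$ is not in the span of $\{\ell^{\otimes d}:\ell\in\Sigma\}$. Then some $f\in F^{\otimes d}$ is annihilated by all these functionals but not by $L^{\otimes d}$. The map $\ell\mapsto\ell^{\otimes d}(f)$ is a homogeneous polynomial in the values of $\ell$ on a basis of $F$. It separates $L$ from $\Sigma$, a contradiction.

The span consists of symmetric tensors, so its dimension is at most $\binom{d+N-1}{N-1}$. Choose a basis of it among the $\ell^{\otimes d}$. ∎

*Proof of Theorem 2.* Let $F=L_q(\nu)$, where $1/p+1/q=1$. For $\varphi\in F$, put
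$$f_\varphi(x)=\int\mathbf 1_{C_t}(x)\varphi(t)\,d\nu(t),\qquad L\varphi=\int_0^1f_\varphi(x)\,dx=\int|C_t|\,\varphi(t)\,d\nu(t).$$
Let $\Sigma$ consist of the functionals $\varphi\mapsto f_\varphi(x)$. The functional $L$ attains its norm, since it is represented by an $L_p$ function. We have $D_p(0)=\|L\|^d$ and, by Hölder's inequality, $D_p(Q)\ge\|L^{\otimes d}-Q\|$.

For separation, we need two functions $f_\varphi$ with disjoint supports and nonzero integrals. In the star case $f_\varphi(x)=\int_x^1\varphi$, so every smooth bump function in $(0,1)$ occurs. In the other two cases, take for $\varphi$ the indicator of the intervals contained in $[0,1/3)$, and then the indicator of those contained in $[2/3,1)$. Theorem 1(a) now gives the first assertion.

For the weighted lower bound, put $\kappa=\|L\|^p\in(0,1]$. Let the random set $u$ contain each $j$ independently with probability $\kappa\gamma_j/(1+\kappa\gamma_j)\ge\kappa\gamma_j/2$. The $p$-th power of the normalized weighted discrepancy equals
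$$\mathbb E\,\frac{D_p(Q_u)^p}{\kappa^{|u|}}\ \ge\ 1-5pn\,\mathbb E e^{-c|u|}\ \ge\ 1-5pn\exp\Bigl(-\tfrac\kappa2(1-e^{-c})\Gamma_d\Bigr).$$
Here we used $(1-x)_+^p\ge1-px$. This gives the lower bound in (1).

For the upper bound, take $n$ independent uniform nodes with weights $1/n$. Each local discrepancy has modulus at most one and variance at most $1/n$. Its $p$-th absolute moment is therefore at most $n^{-1/2}$. So the expected $p$-th power of the weighted discrepancy is at most $n^{-1/2}e^{\Gamma_d}$. The initial weighted discrepancy is at least one, so $n=\lceil\varepsilon^{-2p}e^{2\Gamma_d}\rceil$ suffices. ∎

## 6. Proofs of Theorem 3 and Corollary 4

Scale $S$ so that $\lambda_1=1$. Then $\|Sg\|=1$ and $\langle Sf,Sg\rangle=Lf$. Put $Tf=Sf-(Lf)Sg$. We have $Tg=0$ and $\|Tf\|\le\|Sf\|$, and the range of $T$ is orthogonal to $Sg$.

### Part (a)

Taking the inner product with $(Sg)^{\otimes d}$ turns an algorithm for $S^{\otimes d}$ into one for $L^{\otimes d}$, without increasing the error. So it suffices to consider $n$-term rules $Q$.

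The squared dual norm of a functional $\ell$ on $H_\gamma$ is
$$\ell(g)^2+\gamma\,\|\ell|_{\ker L}\|^2\ \ge\ \ell(g)^2+\gamma\sum_{i\ge1}\ell(v_i)^2 .$$
Tensor products of Hilbert space contractions are contractions. Hence $\sum_{\mathbf i}\gamma_{\mathbf i}Q(v_{\mathbf i})^2\le\|Q\|^2$. With $\eta=ne^{-a\Gamma_d}$, Lemma 6 gives
$$\|L^{\otimes d}-Q\|^2=1-2Q(g^{\otimes d})+\|Q\|^2\ge1-2\sqrt\eta\,\|Q\|+\|Q\|^2\ge1-\eta .\qquad∎$$

### Part (b)

We deform $S$ into operators that are contractions on suitable $L_2$ spaces, sample for those, and extrapolate back.

**The deformation.** Scale $\mu$ so that $\int g^2d\mu=1$, adjusting $\psi$ and $C_0$. For $z\in\mathbb C$, define on the complexified spaces
$$L_zf=\int fg\,(1-z+z\psi)\,d\mu,\qquad S(z)f=(L_zf)\,Sg+zTf .$$
Then $S(1)=S$ and $S(z)g=Sg$. Let $C_1=\max_{|z|\le3}\|S(z)\|$. For $|z|\le3$,
$$\|S(z)f\|\le|Lf|+C_1\|f-(Lf)g\|\le(1+C_1^2\gamma)^{1/2}\|f\|_\gamma .$$
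On the weighted tensor product space, this gives
$$\|S(z)^{\otimes d}\|\le e^{C_1^2\Gamma_d/2}\qquad(|z|\le3).\tag{12}$$

Choose $z_0\in(0,1]$ such that $2C_0^2z_0^2\le1$ and $\tfrac12\le1-z+z\psi\le2$ for $0\le z\le z_0$. For such $z$, put $\mu_z=(1-z+z\psi)\mu$. In $L_2(\mu_z)$, the function $g$ is a unit vector and $L_zf$ is the inner product of $f$ with $g$. Therefore
$$\|S(z)f\|^2=(L_zf)^2+z^2\|T(f-(L_zf)g)\|^2\le(L_zf)^2+\|f-(L_zf)g\|_{L_2(\mu_z)}^2=\|f\|_{L_2(\mu_z)}^2 .$$
Tensorizing this contraction gives
$$\|S(z)^{\otimes d}f\|\le\|f\|_{L_2(\mu_z^d)}\qquad(0\le z\le z_0).\tag{13}$$

**Sampling.** We use a standard argument; compare [WW01]. The kernel of $H_\gamma$ is $g\otimes g+\gamma(K-g\otimes g)$. Let $k_x$ be the kernel functions of the weighted tensor product space. For $0\le z\le z_0$,
$$\Theta:=\int\|k_x\|^2\,d\mu_z^d(x)\le\prod_j(1+C_2\gamma_j)\le e^{C_2\Gamma_d},\qquad C_2=2\int K(x,x)\,d\mu .$$

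Let $\Pi_x$ be the orthogonal projection onto $k_x$. Let $X$ have density $\|k_x\|^2/\Theta$ with respect to $\mu_z^d$. Then $\|f\|_{L_2(\mu_z^d)}^2=\Theta\,\langle(\mathbb E\Pi_X)f,f\rangle$. Since $\Pi_X$ has Hilbert–Schmidt norm one, independent sampling yields points $x_1,\dots,x_M$ with
$$\Bigl\|\mathbb E\Pi_X-\frac1M\sum_i\Pi_{x_i}\Bigr\|_{\rm HS}\le M^{-1/2}.$$
If $\|f\|\le1$ and $f$ vanishes at these points, then (13) gives
$$\|S(z)^{\otimes d}f\|\le e^{C_2\Gamma_d/2}M^{-1/4}.\tag{14}$$

**Extrapolation.** Choose such points for each $z_l=lz_0/k$, $l=1,\dots,k$. Let $\|f\|\le1$, and suppose that $f$ vanishes at all $kM$ points. For a unit vector $y$, consider the polynomial $\Phi(z)=\langle S(z)^{\otimes d}f,y\rangle$, and interpolate it at $z_1,\dots,z_k$.

The absolute values at $1$ of the Lagrange basis polynomials sum to at most
$$\sum_{l=1}^k\frac{(k/z_0)^{k-1}}{(l-1)!\,(k-l)!}\le(2e/z_0)^k .$$
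By Hermite's formula, the interpolation remainder at $1$ is
$$\frac1{2\pi i}\oint_{|z|=3}\frac{\Phi(z)}{z-1}\prod_{l=1}^k\frac{1-z_l}{z-z_l}\,dz .$$
Its modulus is at most $2^{1-k}\max_{|z|=3}|\Phi|$. With $C_3=\max(C_1^2,C_2)/2$, inequalities (12) and (14) give
$$\|S^{\otimes d}f\|\le e^{C_3\Gamma_d}\bigl((2e/z_0)^kM^{-1/4}+2^{1-k}\bigr).$$

Take $k=\lceil2+\log_2(e^{C_3\Gamma_d}/\varepsilon)\rceil$ and $M=\lceil(4e/z_0)^{4k}\rceil$. The right side is then at most $\varepsilon$. So applying $S^{\otimes d}$ to the minimal-norm interpolant of the data has error at most $\varepsilon$. This uses $kM\le C\varepsilon^{-C}e^{C\Gamma_d}$ function values. ∎

### Part (c)

We use Smolyak's construction, as in [WW99, NW18]. Write $S^0f=(Lf)Sg$, which costs one function value. Then
$$S^{\otimes d}=\sum_{u\subseteq[d]}T^{\otimes u}\otimes(S^0)^{\otimes([d]\setminus u)} .$$
The summands act on mutually orthogonal subspaces and have mutually orthogonal ranges. Their squared norms are $\gamma_u\lambda_2^{|u|}$.

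Let $\mathcal U=\{u:\gamma_u\lambda_2^{|u|}>\varepsilon^2\}$, and abbreviate $n^{\rm all}=n^{\rm all}(\varepsilon,d)$. Counting eigenvalues gives $|\mathcal U|\le n^{\rm all}$. The family $\mathcal U$ is closed under taking subsets, so $2^{|u|}\le n^{\rm all}$ for every $u\in\mathcal U$.

For $l\ge1$, take a linear sampling algorithm for $S$ with error at most $4^{-l}$ and minimal cost. Compose it with the projection $f\mapsto f-(Lf)g$ on the input side and with the projection onto $(Sg)^\perp$ on the output side. This costs one more value and gives an algorithm $T_l$ with $\|T-T_l\|\le4^{-l}$.

Put $T_0=0$ and $\Delta_l=T_l-T_{l-1}$. Then $\|\Delta_l\|\le5\cdot4^{-l}$. By hypothesis, $\Delta_l$ uses at most $B^l$ values for some constant $B\ge1$.

For $u\in\mathcal U$ with $k=|u|\ge1$, replace $T^{\otimes u}$ by
$$\sum_{l_1+\dots+l_k\le M}\Delta_{l_1}\otimes\dots\otimes\Delta_{l_k},\qquad M=\lceil\log_2(5^k/\varepsilon)\rceil,$$
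where all $l_j\ge1$. There are at most $2^M$ terms, so the cost is at most $(2B)^M$. The error is at most
$$5^k2^{-M}\sum_{l_1,\dots,l_k\ge1}2^{-(l_1+\dots+l_k)}=5^k2^{-M}\le\varepsilon .$$
Passing to the weighted norms can only reduce this error.

Compute the summand $u=\emptyset$ exactly, and discard the summands with $u\notin\mathcal U$. The error operator retains the orthogonal block structure, so its norm is at most $\varepsilon$. Since $2^M\le2(n^{\rm all})^3/\varepsilon$, the total cost is at most $C(n^{\rm all}/\varepsilon)^C$. ∎

### Part (d)

Suppose that $L$ is not separated. For $f_1,f_2\in\mathcal A$, the pointwise identity $\rho\cdot(\rho f_1f_2)=(\rho f_1)(\rho f_2)$ forces
$$L(\rho)\,L(\rho f_1f_2)=L(\rho f_1)\,L(\rho f_2).$$
If $L\rho=0$, then taking $f_1=f_2$ shows that $L$ vanishes on a dense subspace, which is impossible.

So $f\mapsto L(\rho f)/L(\rho)$ is a unital homomorphism on $\mathcal A$. It is evaluation at some point $x$. By density, $Lf=L(\rho)f(x)/\rho(x)$ for all $f\in H$. ∎

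### Corollary 4

If $\lambda_2=\lambda_1$, then $n^{\rm std}\ge n^{\rm all}\ge2^d$. If $g$ is not a multiple of a kernel function, parts (d) and (a) give the curse.

In the remaining case, use the construction in part (c). The algorithms $T_l$ exist with finite cost, because $S$ is compact and the kernel functions span a dense subspace. For fixed $\varepsilon$, the sets in $\mathcal U$ have bounded size. There are polynomially many of them, and each has bounded cost. So there is no curse.

If the univariate complexity is polynomial in $1/\varepsilon$, then the three conditions of [NW18] hold: polynomial univariate convergence, a simple largest singular value, and a top eigenfunction that is a multiple of a kernel function. The main theorem of [NW18] then gives quasi-polynomial tractability. Conversely, quasi-polynomial tractability excludes the curse and, for $d=1$, gives polynomial complexity. ∎
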